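\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath,mathtools}
\usepackage{enumitem}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\diam}{diam}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\f}{\mathbf f}

\title{Euclidean Skeletons in $L_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The nonlinear Dvoretzky theorem finds, in any $n$-point metric space,
$n^{1-\eps}$ points of Euclidean distortion $O(1/\eps)$. Its proofs pass
through ultrametrics, for which the order $1/\eps$ is necessary even on the
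line. We go below this order for all subsets of $L_p$, $1<p<2$: distortion
$\eps^{-3/4}$ suffices, up to a power of $\log(1/\eps)$. For
$\alpha$-snowflakes of subsets of $L_1$, $1/2\le\alpha<1$, we find the optimal
power of $\eps$, which is $\eps^{1/2-\alpha}$. This is a nonlinear form of
Kashin's theorem. Both results are proved as skeleton theorems for compact
sets, so they also hold for Hausdorff dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,d)$ be a metric space, and write $B(x,r)$ for its closed balls. The
Euclidean distortion $c_2(S,d)$ of a subset $S$ is the infimum of those $D$
for which some map $F$ from $S$ to a Hilbert space satisfies
\[
 d(x,y)\le |F(x)-F(y)|\le D\,d(x,y)\qquad(x,y\in S).
\]
Replacing $|F(x)-F(y)|$ by an ultrametric $\rho(x,y)$ defines the ultrametric
distortion, which is never smaller. For $0<\alpha<1$, the metric $d^\alpha$ is
the $\alpha$-snowflake of $d$. On subsets of $L_p$, the letter $d$ denotes the
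norm distance.

The nonlinear Dvoretzky problem of Bourgain, Figiel and Milman~\cite{BFM} asks
for large subsets of small Euclidean distortion. Following the work
in~\cite{BLMN,MN07,NT}, a general answer was given by the ultrametric skeleton
theorem of Mendel and Naor~\cite{MNh,MNs}. If $X$ is compact, $\mu$ is a Borel
probability measure on $X$, and $\eps\in(0,1)$, then some compact
$S\subseteq X$ of ultrametric distortion $O(1/\eps)$ carries a probability
measure $\nu$ with
\begin{equation}\label{eq:skeleton}
 \nu(B(x,r))\le\mu(B(x,C_\eps r))^{1-\eps}\qquad(x\in X,\ r\ge0),
\end{equation}
where $C_\eps$ is a function of $\eps$ alone. We call any compact $S$ that
carries such a measure an \emph{$\eps$-skeleton} of $(X,d,\mu)$.
Mendel~\cite{Men} recently gave a short proof with $C_\eps=O(1/\eps)$, along
with a two-sided version. Suitable choices of $\mu$ turn \eqref{eq:skeleton}
into lower bounds on the cardinality and the Hausdorff dimension of $S$.

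Expanders show that, for general metric spaces, the order $1/\eps$ is also
optimal for Euclidean distortion~\cite{BLMN,MNh}. In the linear theory, on the
other hand, Dvoretzky's theorem improves greatly in $L_p$ for $p\le2$, as shown
by Kashin~\cite{Kas} and by Figiel, Lindenstrauss and Milman~\cite{FLM}. For
example, $\ell_1^n$ has subspaces of dimension $(1-\eps)n$ and Euclidean
distortion $O(\sqrt{\log(2/\eps)/\eps})$~\cite{GG}. It is natural to ask
whether the nonlinear theorem improves as well. It does for the Hamming cube,
by means of error-correcting codes \cite[Theorem~1.10]{BLMN}. For arbitrary
subsets of $L_p$, $p<2$, we know of no earlier bound better than $O(1/\eps)$
that is independent of the number of points. The bound $O(\sqrt{\log n})$ of
Chang, Naor and Ren~\cite{CNR}, which holds for the whole of an $n$-point subset
of $L_1$, is smaller only when $\eps=O(1/\sqrt{\log n})$. Moreover, an
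improvement cannot come from better ultrametric subsets, because these need
distortion of order $1/\eps$ already in $\{1,\ldots,n\}\subseteq\R$~\cite{BBM}.

This paper makes three contributions.
\begin{enumerate}[label=(\Alph*),leftmargin=2.2em]
\item In $L_p$, $1<p<2$, we lower the exponent of $1/\eps$ in the nonlinear
Dvoretzky theorem from $1$ to $3/4$.
\item For $\alpha$-snowflakes of $L_1$, where ultrametrics give the exponent
$\alpha$, we prove that the optimal exponent is $\alpha-1/2$.
\item We introduce a random decomposition governed by Gaussian width. It plays
the role that the low $M^*$ estimate~\cite{Mil,PT} plays in the linear theory.
\end{enumerate}

Throughout, $C$ denotes universal constants.

\begin{theorem}[Euclidean skeleton]\label{thm:main}
Let $1<p\le2$ and $0<\eps\le1/2$. For every compact $X\subseteq L_p$ and every
Borel probability measure $\mu$ on $X$, there is an $\eps$-skeleton $S$ with
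\[
 c_2(S,d)\le \frac{C}{\eps^{3/4}}\Bigl(\frac{\log(2/\eps)}{p-1}\Bigr)^{C}.
\]
\end{theorem}

\begin{theorem}[Nonlinear Kashin theorem]\label{thm:kashin}
Let $1/2\le\alpha<1$ and $0<\eps\le1/2$.
\begin{enumerate}[label=(\roman*)]
\item For every compact $X\subseteq L_1$ and every Borel probability measure
$\mu$ on $X$, there is an $\eps$-skeleton $S$ with
\[
 c_2(S,d^\alpha)\le C_\alpha\,\eps^{1/2-\alpha}\log^C(2/\eps),
\]
where $C_\alpha$ depends only on $\alpha$.
\item There are arbitrarily large finite $X\subseteq L_1$ in which every subset
$S$ with $|S|\ge|X|^{1-\eps}$ has $c_2(S,d^\alpha)\ge\frac14\eps^{1/2-\alpha}$.
\end{enumerate}
\end{theorem}

In particular, for fixed $p\in(1,2)$, every $n$-point subset of $L_p$ contains
\[
 n^{1-D^{-4/3+o(1)}}
\]
points of Euclidean distortion at most $D$, where $o(1)\to0$ as $D\to\infty$,
uniformly in $n$. For general metric spaces the answer is $n^{1-\Theta(1/D)}$.
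Corollary~\ref{cor:size} records the statements for cardinality and Hausdorff
dimension. With $\alpha=1/p$, Theorem~\ref{thm:kashin} says that the optimal
exponent for sets of indicator functions in $L_p$ is $1/p-1/2$. We do not
determine the optimal exponent for general subsets of $L_p$; see
Remark~\ref{rem:open}.

The proofs start inside an ultrametric skeleton. For each scale we construct a
Euclidean map that separates pairs at that scale and sends small balls to sets
of small Gaussian width. The maps are averages of Kirszbraun extensions over
stable random projections, a device that goes back to Marcus and
Pisier~\cite{MP}. What is added here is the width estimate, and the fact that it
grows only by a factor of about $\sqrt L$ when $L$ scales are taken together.
The decomposition converts this estimate into two bounds on a large subset: a
Lipschitz constant of about $\sqrt{L/\eps}$, and a stretch of only about
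$\sqrt L$ on whole clusters. The second bound lets us switch off each map
gradually over $L$ scales, at the price of a stretch $1/(\eps\sqrt L)$ across
the gaps between clusters. The choice $L=\eps^{-1/2}$ gives the exponent $3/4$.

Section~\ref{sec:decomp} contains the decomposition, and
Section~\ref{sec:maps} constructs the maps. Section~\ref{sec:finite} combines
them for finite spaces and proves the lower bound. Section~\ref{sec:skeleton}
passes to compact spaces and completes the proofs.

\section{Decompositions}\label{sec:decomp}

In Sections~\ref{sec:decomp} and~\ref{sec:maps}, Euclidean spaces are real and
finite-dimensional, and $g,g'$ are standard Gaussian vectors. The Gaussian width
of a nonempty finite set $T$ is
\[
 w(T)=\E\max_{u\in T}\langle g,u\rangle .
\]
It is invariant under translations and reflections, it is subadditive under
Minkowski sums, and $\diam(T)\le\sqrt{2\pi}\,w(T)$. We need three further facts.
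First, if $\Phi$ is a $1$-Lipschitz map between Euclidean spaces and
$\Psi:T\to\R$ is arbitrary, the Sudakov--Fernique inequality for processes with
equal means \cite[Theorem~2.2.3]{AT} gives
\begin{equation}\label{eq:SF}
 \E\max_{u\in T}\bigl(\langle g,\Phi(u)\rangle-\Psi(u)\bigr)
 \le\E\max_{u\in T}\bigl(\langle g',u\rangle-\Psi(u)\bigr).
\end{equation}
In particular $w(\Phi(T))\le w(T)$. Second, by the inequality of McMullen and
Vitale for the Wills functional~\cite{McM,Vit},
\begin{equation}\label{eq:Wills}
 \E\exp\Bigl(\max_{u\in T}\bigl(\langle g,u\rangle-|u|^2/2\bigr)\Bigr)\le e^{w(T)}.
\end{equation}
Third, if $0\in T$ and $s>0$, Gaussian concentration \cite[Theorem~2.1.1]{AT}
and the bound on $\diam(T)$ give
\begin{equation}\label{eq:conc}
 \Pr\Bigl[\max_{u\in T}\langle g,u\rangle>(1+\sqrt{2\pi}\,s)\,w(T)\Bigr]\le e^{-s^2/2}.
\end{equation}

Two points lie in the same \emph{$\delta$-component} of a set $Y$ if they are
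joined by a finite sequence in $Y$ whose steps have length at most $\delta$.
The next proof uses correlated sampling in the manner of~\cite{CKR,KT}, with a
survival rule like those of~\cite{MN07,NT}. Gaussian densities take the place
of the balls used in~\cite{CKR,MN07,NT}.

\begin{lemma}[Gaussian decomposition]\label{lem:decomp}
Let $(Z,d)$ be a finite metric space, let $G$ map $Z$ to a Euclidean space, and
let $\delta,M>0$, $K\ge2$ and $t\ge0$. Suppose that
\[
 w\bigl(G(B(x,R))\bigr)\le MR\sqrt{\max\{1,t\}}\qquad(x\in Z,\ R>0).
\]
Then there is a random subset $Y\subseteq Z$ such that
\begin{enumerate}[label=(\alph*)]
\item $\Pr[x\in Y]\ge e^{-3t/K}$ for every $x\in Z$;
\item if $x,y$ lie in the same $\delta$-component of $Y$,
$R\in\{\delta,K\delta\}$, and $d(x,y)\le R$, then
\[
 |G(x)-G(y)|^2\le C\sqrt{\log K}\;M^2K\delta R .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
If $t\le1$, take $Y=Z$. Then $|G(x)-G(y)|^2\le2\pi M^2R^2\le2\pi M^2K\delta R$.

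Let $t>1$ and put $\sigma=KM\delta/\sqrt t$. Let $\gamma_x$ be the density of
$G(x)+\sigma g$, and let $\Gamma_x=\max_{y\in B(x,\delta)}\gamma_y$. Applying
\eqref{eq:Wills} to the vectors $(G(y)-G(x))/\sigma$, $y\in B(x,\delta)$, gives
\begin{equation}\label{eq:envelope}
 \int\Gamma_x=\E\,\frac{\Gamma_x}{\gamma_x}\bigl(G(x)+\sigma g\bigr)
 \le e^{M\delta\sqrt t/\sigma}=e^{t/K}.
\end{equation}
Put $Q=1+\sqrt{4\pi\log(2K)}$. Call a vector $c$ \emph{typical for $x$} if
\begin{equation}\label{eq:typical}
 \langle c-G(x),G(y)-G(x)\rangle\le QM^2K\delta R
 \qquad\bigl(R\in\{\delta,K\delta\},\ y\in B(x,R)\bigr).
\end{equation}
The right-hand side equals $Q\sigma MR\sqrt t$. Hence, by \eqref{eq:conc}, the
typical vectors have $\gamma_x$-measure at least $1-1/K$.

Sample independent points $(c_i,s_i)$, $i\ge1$, uniformly from the region
$\{(c,s):0\le s\le\max_{x\in Z}\gamma_x(c)\}$. Let $i(x)$ be the first index with
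$s_i\le\Gamma_x(c_i)$. Put $x$ in $Y$ if
$s_{i(x)}\le\gamma_x(c_{i(x)})$ and $c_{i(x)}$ is typical for $x$. The point of
index $i(x)$ is uniform under the graph of $\Gamma_x$. By \eqref{eq:envelope},
\[
 \Pr[x\in Y]\ge(1-1/K)e^{-t/K}\ge e^{-3t/K}.
\]

Suppose that $x,y\in Y$ and $d(x,y)\le\delta$. Since $\gamma_x\le\Gamma_y$, we
have $i(y)\le i(x)$, and by symmetry $i(x)=i(y)$. Thus all points of a
$\delta$-component of $Y$ share one vector $c$, which is typical for each of
them. For $x,y,R$ as in (b), add \eqref{eq:typical} to the same inequality with
$x$ and $y$ exchanged. The vector $c$ cancels, leaving
$|G(x)-G(y)|^2\le2QM^2K\delta R$.
\end{proof}

\section{Maps of small Gaussian width}\label{sec:maps}

In this section $1<p\le2$ and $X\subseteq L_p$ is finite. Let $\xi$ be a
symmetric $p$-stable variable with $\E e^{is\xi}=e^{-|s|^p}$. Integration against
a $p$-stable random measure gives a random function $f:X\to\R$ such that
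$f(x)-f(y)$ has the law of $d(x,y)\xi$. Fix independent copies $f_1,f_2,\ldots$
of $f$. It is important that the same copies are used at all scales. When
the sample size $\tau$ is understood, write $\f=(f_1,\ldots,f_\tau):X\to\R^\tau$.

\begin{lemma}[Averaging]\label{lem:average}
Let $\Phi$ be a random $1$-Lipschitz map from $\R^\tau$ to a Euclidean space. It
may depend on $\f$, and is assumed to range over a finite set of maps. Put
$D(x)=\E\,\Phi(\f(x))$. Then
\[
 w\bigl(D(B(x,R))\bigr)\le C(p-1)^{-3/2}\,\tau R\qquad(x\in X,\ R>0).
\]
\end{lemma}

\begin{proof}
Let $s=(1+p)/2$ and $s'=s/(s-1)$. For $\lambda>0$ and $z\in\R^\tau$ put
$\Psi(z)=\sum_i|z_i|^s/(s\lambda^{s-1})$. Write $z_y=\f(y)-\f(x)$. Take $g$
independent of $(\f,\Phi)$, and let $y(g)$ maximize $\langle g,D(y)\rangle$ over
$y\in B(x,R)$. The width in question equals
\[
 \E\bigl\langle g,\Phi(\f(y(g)))\bigr\rangle
 \le\E\max_{y\in B(x,R)}\bigl(\langle g,\Phi(\f(x)+z_y)\rangle-\Psi(z_y)\bigr)
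 +\E\,\Psi(z_{y(g)}).
\]
Condition on $(\f,\Phi)$ and apply \eqref{eq:SF}. This bounds the first term by
\[
 \E\sup_{z\in\R^\tau}\bigl(\langle g',z\rangle-\Psi(z)\bigr)
 =\frac{\tau\lambda}{s'}\,\E|g'_1|^{s'}.
\]
The map $D$ is deterministic, so $y(g)$ is independent of $\f$. The second term
is therefore at most $\tau R^s\E|\xi|^s/(s\lambda^{s-1})$. Optimizing in
$\lambda$ gives the bound $\tau R\,\|\xi\|_s\|g'_1\|_{s'}$. Finally,
$\|g'_1\|_{s'}\le C(p-1)^{-1/2}$, and the tail bound $\Pr[|\xi|>u]\le Cu^{-p}$
gives $\|\xi\|_s\le C/(p-1)$.
\end{proof}

For $r>0$, regard $\phi_r(x)=re^{if(x)/r}$ as a vector in $L_2$ of the underlying
probability space. The real span of these vectors is a Euclidean space $H_r$. We
have $|\phi_r(x)|=r$ and
\begin{equation}\label{eq:phi}
 |\phi_r(x)-\phi_r(y)|^2=2r^2\bigl(1-e^{-(d(x,y)/r)^p}\bigr)\le2r\min\{r,d(x,y)\}.
\end{equation}
On a set with a small covering number, $\phi_r$ can be recovered approximately
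from a small sample.

\begin{lemma}[Recovery]\label{lem:recovery}
Let $r>0$, $0<\theta<1$ and $n\ge1$. Suppose that $Y\subseteq X$ is covered by at
most $e^n$ sets of diameter at most $\theta^2r/2$, and let
$\tau\ge45n/\theta^3$ be an integer. There is a random $2\tau^{-1/2}$-Lipschitz
map $\Phi:\R^\tau\to H_r$, determined by $\f$ and ranging over a finite set of
maps, such that $D(x)=\E\,\Phi(\f(x))$ satisfies
\begin{align}
 |D(x)-\phi_r(x)|&\le6\theta r &&(x\in Y),\label{eq:approx}\\
 |D(x)-D(y)|&\le2|\phi_r(x)-\phi_r(y)| &&(x,y\in X).\label{eq:holder}
\end{align}
\end{lemma}

\begin{proof}
We may assume that $Y$ is nonempty. Define $\zeta:\R^\tau\to\mathbb C^\tau$ by
$\zeta(z)=\tau^{-1/2}(re^{iz_j/r})_{j\le\tau}$. This map is
$\tau^{-1/2}$-Lipschitz. For $h=\zeta\circ\f$ we have
\begin{equation}\label{eq:unbiased}
 \E|h(x)-h(y)|^2=|\phi_r(x)-\phi_r(y)|^2 .
\end{equation}
Let $N\subseteq Y$ be a maximal set whose points have $\phi_r$-images at mutual
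distances greater than $\theta r$. By \eqref{eq:phi}, each covering set contains
at most one point of $N$, so $|N|\le e^n$.

For distinct $x,y\in N$, the quantity $|h(x)-h(y)|^2$ is an average of $\tau$
independent variables with values in $[0,4r^2]$ and mean at least $\theta^2r^2$.
By Chernoff's bound, it falls below a quarter of its mean with probability at
most $e^{-\tau\theta^2/15}$. Hence, outside an event of probability at most
$e^{2n-\tau\theta^2/15}\le\theta$, the map $h(x)\mapsto\phi_r(x)$ is
$2$-Lipschitz on $h(N)$. Call such configurations $(h(x))_{x\in N}$ good.

Divide the bounded set of good configurations into finitely many Borel pieces of
diameter at most $\theta r$. In each piece choose one configuration, and extend
its map to a $2$-Lipschitz map $U:\mathbb C^\tau\to H_r$ by Kirszbraun's
theorem~\cite{Kir}. Use this $U$ on the whole piece. For configurations that are
not good, use $U=0$. Put $\Phi=U\circ\zeta$.

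Inequality \eqref{eq:holder} follows from \eqref{eq:unbiased}. For $x\in N$, the
error $|U(h(x))-\phi_r(x)|$ is at most $2\theta r$ for good configurations and
equals $r$ otherwise. Thus $|D(x)-\phi_r(x)|\le3\theta r$ on $N$. The maximality
of $N$ and \eqref{eq:holder} now give \eqref{eq:approx}.
\end{proof}

From now on we use the notation
\[
 r_k=2^{-k}\quad(k\in\Z),\qquad K=2^\ell\ \text{ for an integer }\ell\ge30,
 \qquad\kappa=10\ell/K .
\]
We write $u\preceq v$ if $u\le(\ell/(p-1))^Cv$. Given an ultrametric $\rho$ with
$d\le\rho\le Kd$, the \emph{cluster of level $k$} containing $x$ is
$A_k(x)=\{y:\rho(x,y)\le r_k\}$. The clusters form nested partitions, each
cluster of level $k$ has diameter at most $r_k$, and
\begin{equation}\label{eq:cluster}
 B(x,r_k)\subseteq A_{k-\ell}(x).
\end{equation}
It follows that an $r_j$-component of any subset lies in one cluster of level
$j-\ell$, and so has diameter at most $Kr_j$.

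\begin{lemma}[Hierarchy of maps]\label{lem:hierarchy}
Let $X\subseteq L_p$ be finite and of ultrametric distortion at most $K$. Let
$\mu$ be a probability measure on $X$ with full support, and let
$L\in\{1,\ldots,K\}$. There are a subset $S\subseteq X$ with
\begin{equation}\label{eq:large}
 \sum_{x\in S}\mu(x)^{1-\kappa}\ge1
\end{equation}
and maps $G_k:S\to H_{r_k}$, $k\in\Z$, with the following properties. For
$x,y\in S$ write $\Delta_k=|G_k(x)-G_k(y)|$.
\begin{enumerate}[label=(\Alph*)]
\item\label{h:sep} If $d(x,y)>r_k/2$, then $\Delta_k\ge r_k/2$.
\item\label{h:holder} $\Delta_k\le7\ell\min\bigl\{r_k,\sqrt{r_kd(x,y)}\bigr\}$.
\item\label{h:lip} If $d(x,y)\le r_j$, then
$\sum_{k\ge j-L}\Delta_k^2\preceq LKr_j^2$.
\item\label{h:comp} If $x,y$ lie in the same $r_j$-component of $S$, then
$\sum_{k\ge j-L}\Delta_k^2\preceq LK^2r_j^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\theta=1/(500\ell)$, $a=\lceil\log_2(2/\theta^2)\rceil$ and $b=\ell+a$. Then
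$2^a\le10^6\ell^2\le K$. Hence $b\le2\ell$ and $2^b\preceq K$. Define
\[
 e_k(x)=\log\frac{\mu(A_{k-\ell}(x))}{\mu(A_{k+a}(x))}.
\]
Only finitely many of these functions are nonzero, and by telescoping,
\begin{equation}\label{eq:telescope}
 \sum_{k\in\Z}e_k(x)=b\log\frac1{\mu(x)} .
\end{equation}
Let $m_k(x)$ be the least integer $m\ge0$ with $e_k(x)\le2^m$. Thus
$2^{m_k(x)}\le1+2e_k(x)$. This number will determine the sample size used at $x$
and scale $r_k$.

We first limit the number of sample sizes that occur at one scale. For each $k$,
independently choose an integer $m_k^*>\ell$ with $\Pr[m_k^*=m]=2^{\ell-m}$. Put
\[
 \mathcal M_k=\{0,\ldots,\ell,m_k^*\},\qquad
 X'=\{x\in X:m_k(x)\in\mathcal M_k\text{ for all }k\}.
\]
If $m=m_k(x)>\ell$, then $2^{\ell-m}\ge\exp(-2^{m-\ell})\ge\exp(-2e_k(x)/K)$. By
\eqref{eq:telescope},
\begin{equation}\label{eq:first-loss}
 \Pr[x\in X']\ge\mu(x)^{2b/K}.
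\end{equation}
Condition on these choices. The functions $e_k$ and $m_k$ keep their original
definitions.

We next define $G_k$, separately on each set $A\cap X'$, where $A$ is a cluster of
level $k-\ell$. For $m\in\mathcal M_k$, the set $Y_m=\{x\in A:m_k(x)\le m\}$ is a
union of clusters of level $k+a$, each of measure at least $e^{-2^m}\mu(A)$.
There are at most $e^{2^m}$ of them, and their diameters are at most
$\theta^2r_k/2$. Apply Lemma~\ref{lem:recovery} to $Y_m$, with $r=r_k$ and sample
size $\tau_m=45\theta^{-3}2^m$, and call the resulting map $D_{k,m}$.

Let $\Theta_k(u)=u-P_k(u)$, where $P_k$ is the nearest-point projection onto the
ball of radius $12\theta r_k$ about the origin. The map $\Theta_k$ is
$1$-Lipschitz, vanishes on that ball, and moves points by at most
$12\theta r_k$. For $m\ge1$ let $m^-=\min\{m-1,\ell\}$. If $m\in\mathcal M_k$,
this is the predecessor of $m$ in $\mathcal M_k$. Set
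\begin{equation}\label{eq:G}
 G_k=D_{k,0}+\sum_{m\in\mathcal M_k\setminus\{0\}}\Theta_k\circ(D_{k,m}-D_{k,m^-}).
\end{equation}
Without the maps $\Theta_k$, this sum would telescope to $D_{k,m_k^*}$. Since
$A\cap X'\subseteq Y_{m_k^*}$, \eqref{eq:approx} gives
\begin{equation}\label{eq:G-phi}
 |G_k(x)-\phi_{r_k}(x)|\le(12\ell+18)\theta r_k\le r_k/20\qquad(x\in X').
\end{equation}
If $d(x,y)>r_k/2$, then $|\phi_{r_k}(x)-\phi_{r_k}(y)|\ge0.66r_k$ by
\eqref{eq:phi}. This proves \ref{h:sep} on $X'$. If $x,y$ lie in the same cluster
$A$, then \ref{h:holder} follows from \eqref{eq:phi}, \eqref{eq:holder} and
$2\sqrt2(2\ell+3)\le7\ell$. Otherwise $d(x,y)>r_k$ by \eqref{eq:cluster}, and
\ref{h:holder} follows from \eqref{eq:G-phi}.

We now estimate widths. For $j\in\Z$ put
\[
 I_j=\{k:j-L\le k\le j-b\},\qquad t_j(x)=\frac1L\sum_{k\in I_j}e_k(x).
\]
Let $Z$ be the intersection of $X'$ with a cluster of level $j-\ell$, and suppose
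that $Z$ and $I_j$ are nonempty. For $k\in I_j$ we have $k+a\le j-\ell$. Therefore
$e_k$, $m_k$ and $t_j$ are constant on $Z$, and $G_k$ is given on all of $Z$ by
a single instance of \eqref{eq:G}. If $m\in\mathcal M_k$ and $m>m_k$, then
$Z\subseteq Y_{m^-}\subseteq Y_m$. By \eqref{eq:approx}, the term of index $m$ in
\eqref{eq:G} then vanishes on $Z$. So this term contributes only when $k$ belongs
to
\[
 J_m=\{k\in I_j:m\in\mathcal M_k,\ m\le m_k\}.
\]

Let $B$ be a ball of radius $R$ in $Z$. The maps $D_{k,m}$, $k\in J_m$, are all
computed from $f_1,\ldots,f_{\tau_m}$. Their direct sum is thus the average of a
random $2\sqrt{|J_m|/\tau_m}$-Lipschitz function of that sample. By
Lemma~\ref{lem:average}, it sends $B$ to a set of width
$\preceq R\sqrt{|J_m|2^m}$. The same bound holds for $(D_{k,m^-})_{k\in J_m}$. By
subadditivity and \eqref{eq:SF}, the map $G=(G_k)_{k\in I_j}$ satisfies
\[
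 w(G(B))\preceq R\sum_{m\ge0}\sqrt{|J_m|2^m}.
\]
Put $T=\sum_{k\in I_j}2^{m_k}$, so that $T\le3L\max\{1,t_j\}$. We have
$|J_m|\le L$ and $|J_m|2^m\le T$. The terms with $2^m\le T/L$ therefore sum to at
most $C\sqrt T$. There are at most $1+\log_2L\le1+\ell$ other nonzero terms, and
each is at most $\sqrt T$. Hence
\[
 w(G(B))\le MR\sqrt{\max\{1,t_j\}},\qquad\text{where }M\preceq\sqrt L .
\]

Apply Lemma~\ref{lem:decomp} to $(Z,G)$ with $\delta=r_j$, independently for all
$j$ and $Z$. Let $S$ consist of the points of $X'$ that are never discarded. Each
$k$ belongs to at most $L$ of the sets $I_j$, so $\sum_jt_j(x)\le\sum_ke_k(x)$.
By \eqref{eq:telescope} and \eqref{eq:first-loss}, the unconditional probability
that $x\in S$ is at least $\mu(x)^{5b/K}\ge\mu(x)^\kappa$. The left-hand side of
\eqref{eq:large} thus has expectation at least $1$. Fix an outcome for which
\eqref{eq:large} holds.

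Finally, let $x,y$ lie in the same $r_j$-component of $S$, and let
$d(x,y)\le R\in\{r_j,Kr_j\}$. This component lies in one of the sets $Z$.
Lemma~\ref{lem:decomp} and \ref{h:holder} give, respectively,
\[
 \sum_{k\in I_j}\Delta_k^2\preceq LKr_jR,\qquad
 \sum_{k>j-b}\Delta_k^2\le49\ell^2\,2^br_jR\preceq Kr_jR .
\]
The choice $R=r_j$ proves \ref{h:lip}. The choice $R=Kr_j$, which is always
permitted, proves \ref{h:comp}.
\end{proof}

\section{Euclidean subsets of finite spaces}\label{sec:finite}

\begin{proposition}\label{prop:finite}
Let $X$ be a finite metric space of ultrametric distortion at most $K$, and let
$\mu$ be a probability measure on $X$ with full support.
\begin{enumerate}[label=(\roman*)]
\item If $X\subseteq L_p$ and $1<p\le2$, then some $S\subseteq X$ satisfies
\eqref{eq:large} and $c_2(S,d)\preceq K^{3/4}$.
\item If $X\subseteq L_1$, $1/2\le\alpha<1$ and $\ell\ge2/(1-\alpha)$, then some
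$S\subseteq X$ satisfies \eqref{eq:large} and
$c_2(S,d^\alpha)\le\ell^CK^{\alpha-1/2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Both parts use Lemma~\ref{lem:hierarchy}, with different values of $L$. Given its
output, choose one point in each $r_j$-component of $S$, and let $\pi_j(x)$ be the
point chosen in the component of $x$. Put $E_{k,j}(x)=G_k(\pi_j(x))-G_k(x)$. By
\ref{h:comp},
\begin{equation}\label{eq:E-joint}
 \Bigl(\sum_{k\ge j-L}|E_{k,j}(x)|^2\Bigr)^{1/2}\preceq\sqrt L\,Kr_j .
\end{equation}
By \ref{h:holder} and $d(x,\pi_j(x))\le Kr_j$,
\begin{equation}\label{eq:E-small}
 |E_{k,j}(x)|\le7\ell\sqrt{Kr_jr_k}\le r_k/8\qquad(j\ge k+2\ell).
\end{equation}
The embeddings will be orthogonal sums $F=(F_k)_{k\in\Z}$, with each coordinate
translated to vanish at a fixed point of $S$. For distinct $x,y\in S$, we let $n$
be the integer with $r_n/2<d(x,y)\le r_n$. Note that $\pi_j(x)=\pi_j(y)$ for all
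$j\le n$.

(i) Take $\Lambda=\lceil\sqrt K\rceil$ and $L=2\Lambda$, and define
\[
 F_k=\frac1\Lambda\sum_{j=k+\Lambda+1}^{k+L}G_k\circ\pi_j .
\]
Since $\Lambda\ge2\ell$, \ref{h:sep} and \eqref{eq:E-small} give
$|F_n(x)-F_n(y)|\ge r_n/4$.

For the upper bound, only the indices $j>n$ contribute, so
\[
 F_k(x)-F_k(y)=\lambda_k\bigl(G_k(x)-G_k(y)\bigr)
 +\frac1\Lambda\sum_{j>n}\mathbf 1_{\{\Lambda<j-k\le L\}}\bigl(E_{k,j}(x)-E_{k,j}(y)\bigr).
\]
Here $0\le\lambda_k\le1$, and $\lambda_k=0$ for $k\le n-L$. Take the $\ell_2$ norm
over $k$. Use \ref{h:lip} for the first term, and \eqref{eq:E-joint} for each $j$
in the second. This gives
\[
 |F(x)-F(y)|\preceq\sqrt{LK}\,r_n+\frac{\sqrt L\,K}{\Lambda}\sum_{j>n}r_j
 \preceq K^{3/4}r_n .
\]

(ii) In this part, write $d_1$ for the $L_1$ distance. Let $p=1+1/\ell$ and
$d=d_1^{1/p}$. The space $(X,d)$ is isometric to a subset of $L_p$: send each
function to the indicator of the region between its graph and zero. Its
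ultrametric distortion is at most $K$, and the factors hidden by $\preceq$ are now
at most $\ell^C$. We must embed $d_1^\alpha=d^\beta$, where $\beta=\alpha p$. Our
assumptions give $1/2\le\beta\le1-1/\ell$ and $K^\beta\le2K^\alpha$.

Take $L=\ell^2$ and, with weights as in Assouad's embedding~\cite{As}, define
\[
 F_k=r_k^{\beta-1}\,G_k\circ\pi_{k+L}.
\]
As before, $|F_n(x)-F_n(y)|\ge r_n^\beta/4$. For $k\le n-L$ we have
$F_k(x)=F_k(y)$. For the other $k$,
\[
 |F_k(x)-F_k(y)|\le r_k^{\beta-1}\Delta_k
 +r_k^{\beta-1}\bigl(|E_{k,k+L}(x)|+|E_{k,k+L}(y)|\bigr).
\]
By \eqref{eq:E-joint}, the second terms have sum
\[
 \preceq K2^{-L}\sum_{k>n-L}r_k^\beta\preceq K2^{-(1-\beta)L}r_n^\beta\le r_n^\beta .
\]
We divide the terms $r_k^{\beta-1}\Delta_k$ into three ranges. For
$n-L<k\le n-\ell$ we have $r_k\ge Kr_n$, so by \ref{h:lip} their $\ell_2$ norm is
\[
 \preceq(Kr_n)^{\beta-1}\sqrt K\,r_n=K^{\beta-1/2}r_n^\beta .
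\]
By \ref{h:holder}, each of the $\ell$ terms with $n-\ell<k\le n$ is at most
$7\ell K^{\beta-1/2}r_n^\beta$, and the terms with $k>n$ sum to at most
$C\ell r_n^\beta$. Altogether $|F(x)-F(y)|\preceq K^{\alpha-1/2}r_n^\beta$.
\end{proof}

The lower bound is a large-alphabet version of the argument for the cube in
\cite[Section~6.2]{BLMN}. It rests on Ball's Markov type inequality~\cite{Ball}:
for a stationary reversible Markov chain $(W_i)$ on a finite set, and any map $F$
from that set to a Hilbert space,
\begin{equation}\label{eq:Markov}
 \E|F(W_N)-F(W_0)|^2\le N\,\E|F(W_1)-F(W_0)|^2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:kashin}(ii)]
Let $N=\lfloor1/(2\eps)\rfloor$ and $q\ge100N^2$. Give $X=\{1,\ldots,q\}^N$ the
Hamming metric, which embeds isometrically in $L_1$. Suppose that
$|S|\ge|X|^{1-\eps}$, so that $|S|\ge q^{N-1/2}$. While some axis-parallel line
contains at least one but fewer than $\sqrt q/N$ of the remaining points of $S$,
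delete these points. There are $Nq^{N-1}$ lines, so fewer than $q^{N-1/2}$ points
are deleted. The remaining set $S'$ is nonempty, and a line that meets it does so
in at least $10$ points.

Start at a uniform point of $S'$. At each step choose a coordinate uniformly, and
move to a uniform point of $S'$ on the line in that direction. This chain is
stationary and reversible. A given coordinate is chosen during the first $N$
steps with probability at least $1-1/e$. At its last update it receives a value
different from its initial one with probability at least $9/10$. Hence
$\E\,d(W_N,W_0)\ge N/2$. If $F$ embeds $(S,d^\alpha)$ with distortion $D$, then
Jensen's inequality and \eqref{eq:Markov} give $(N/2)^{2\alpha}\le ND^2$. Since
$N\ge1/(4\eps)$, we obtain $D\ge\frac14\eps^{1/2-\alpha}$.
\end{proof}

\begin{remark}\label{rem:aspect}
The snowflake can be removed when the range of distances is limited. Let
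$X\subseteq L_1$ be finite, and let its largest distance be at most $2^s$ times
its smallest, where $s\ge1$ is an integer. Pass to a subset of size at least
$|X|^{1-C/K}$ and ultrametric distortion at most $K$. For $p=1+1/s$, the metric
$d^{1/p}$ is within a factor $2$ of a multiple of $d$. If $s<K$, apply
Lemma~\ref{lem:hierarchy} to it with the uniform measure and $L=s+1$, and keep the
maps $G_k$ for the scales that occur. By \ref{h:sep} and \ref{h:lip}, their sum has
distortion $\preceq\sqrt{LK}$. If $s\ge K$, the ultrametric itself has distortion
at most $\sqrt{sK}$. Thus $X$ has $|X|^{1-\eps}$ points of Euclidean distortion at
most $C\eps^{-1/2}(s\log(2/\eps))^C$. The preceding proof is valid for $\alpha=1$,
and shows that the exponent $1/2$ is optimal here.
\end{remark}

\section{Euclidean skeleton theorem}\label{sec:skeleton}

We use the ultrametric skeleton theorem in the following form
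\cite[Theorem~3.1]{Men}.

\begin{theorem}\label{thm:ultra}
For a compact metric probability space $(X,d,\mu)$ and an integer $t\ge2$, some
compact $S_0\subseteq X$ of ultrametric distortion at most $16t$ carries a Borel
probability measure $\mu_0$ with $\mu_0(B(x,r))\le\mu(B(x,33tr))^{1-1/t}$ for all
$x\in X$ and $r\ge0$.
\end{theorem}

We also use the standard construction of a measure from a flow; see
\cite[Section~3]{Men}. Consider a locally finite rooted tree without leaves whose
vertices are labeled by nonempty compact sets. Assume that the children of a
vertex are disjoint subsets of it, and that diameters tend to zero along
branches. Let $\omega$ be a positive function on the vertices that equals $1$ at
the root and satisfies
\begin{equation}\label{eq:subadditive}
 \omega(A)\le\sum_{A'\text{ child of }A}\omega(A').
\end{equation}
Give the root mass $1$, and divide the mass of each vertex among its children in
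proportion to $\omega$. This defines a probability measure on the compact set of
branch limits. By induction, the mass of each vertex $A$ is positive and at most
$\omega(A)$.

The proof below creates gaps in the sequence of scales and applies
Proposition~\ref{prop:finite} between consecutive gaps. Reductions of this kind
appear in~\cite{BLMN,MNh}.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:kashin}(i)]
For Theorem~\ref{thm:main}, set $\alpha=1$. Choose $K=2^\ell$ with $\ell\ge30$ such
that
\[
 (10\ell+17)/K\le\eps,\qquad K\le C\eps^{-1}\log(2/\eps).
\]
Apply Theorem~\ref{thm:ultra} with $t=K/16$. If $\alpha<1$ and
$\ell<2/(1-\alpha)$, then $K$ is bounded in terms of $\alpha$, and $S_0$ is already
the required skeleton. Otherwise, let $D$ be the distortion bound in the relevant
part of Proposition~\ref{prop:finite}. It suffices to find an $\eps$-skeleton with
$c_2(S,d^\alpha)\le12D$.

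Replace $S_0$ by the support of $\mu_0$, and rescale so that its ultrametric
satisfies $\rho\le1$. There are finitely many clusters at each level. They are
compact and have positive measure. Put $h=\ell+2$.

Let $A$ be a cluster of level $k$. Choose $i\in\{0,\ldots,K-1\}$ uniformly. Inside
every cluster of level $k+ih$ contained in $A$, keep just one cluster of level
$k+(i+1)h$, chosen with probability proportional to $\mu_0$. A cluster
$A'=A_{k+Kh}(x)\subseteq A$ survives with probability
\[
 \frac1K\sum_{i=0}^{K-1}\frac{\mu_0(A_{k+(i+1)h}(x))}{\mu_0(A_{k+ih}(x))}
 \ge\Bigl(\frac{\mu_0(A')}{\mu_0(A)}\Bigr)^{1/K},
\]
by the arithmetic--geometric mean inequality. For some outcome, therefore, the
surviving clusters $A'$ satisfy \eqref{eq:subadditive} with
$\omega=\mu_0^{1-1/K}$. Make them the children of $A$. Starting with $A=S_0$ and
$k=0$ and iterating, we obtain a compact set $S_1$ and a probability measure
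$\mu_1$ with support $S_1$ such that
\begin{equation}\label{eq:mu1}
 \mu_1(A)\le\mu_0(A)^{1-1/K}
\end{equation}
for every cluster $A$ whose level is a nonnegative multiple of $Kh$.

Call a level $k$ \emph{isolating} for $x\in S_1$ if
$A_{k-h}(x)\cap S_1\subseteq A_k(x)$. This property depends only on $k$ and
$A_k(x)$. By construction, every interval $(nKh,(n+1)Kh]$, $n\ge0$, contains an
isolating level for $x$. Since $r_{k-h}=4Kr_k$, an isolating level satisfies
\begin{equation}\label{eq:isolated}
 d(x,y)>4r_k\qquad(y\in S_1\setminus A_k(x)).
\end{equation}

We build a second tree, with root $S_1$ at level $0$. Let $A$ be a vertex of level
$k$; it will be the intersection of $S_1$ with a cluster of that level. For
$x\in A$, let $k(x)$ be the first isolating level greater than $k$, so that
$k(x)\le k+2Kh$. The sets $A_{k(x)}(x)\cap S_1$ form a finite partition of $A$.
Choose a representative in each part $A'$, give it weight $\mu_1(A')/\mu_1(A)$, and
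apply Proposition~\ref{prop:finite} to the representatives. The selected parts,
with their levels, are the children of $A$. By \eqref{eq:large}, inequality
\eqref{eq:subadditive} holds with $\omega=\mu_1^{1-\kappa}$. We obtain a compact
set $S\subseteq S_1$ and a probability measure $\nu$ on it with
\begin{equation}\label{eq:nu}
 \nu(A)\le\mu_1(A)^{1-\kappa}
\end{equation}
for every vertex $A$ of the second tree.

We now embed $S$. For a vertex $A$ of level $k$, the proposition supplies a
Euclidean map $F_A$ on the representatives of its children, whose distances lie
between $d^\alpha$ and $Dd^\alpha$. Translate it to vanish at one of them, so that
$|F_A|\le Dr_k^\alpha$. For $x\in S\cap A$, let $\widetilde F_A(x)$ be the value of
$F_A$ at the representative of the child containing $x$. Put $\widetilde F_A=0$ on
$S\setminus A$, and let $F$ be the orthogonal sum of all the maps
$\widetilde F_A$.

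For distinct $x,y\in S$, let $A$ be the last vertex common to their branches, and
let $k',k''$ be the levels of the children that contain them. By
\eqref{eq:isolated}, both $r_{k'}$ and $r_{k''}$ are less than $d(x,y)/4$. Hence
\[
 \tfrac12d(x,y)^\alpha\le|\widetilde F_A(x)-\widetilde F_A(y)|\le2D\,d(x,y)^\alpha .
\]
The strict ancestors of $A$ contribute nothing to $F(x)-F(y)$. The later vertices
on the two branches contribute at most
\[
 D\sum_{k\ge k'}r_k^\alpha+D\sum_{k\ge k''}r_k^\alpha\le4D\,d(x,y)^\alpha .
\]
Thus $c_2(S,d^\alpha)\le12D$.

It remains to check \eqref{eq:skeleton}. Let $x\in X$ and $r>0$. We may assume that
$B(x,r)$ contains a point $y\in S$. Choose $k\in\Z$ with $2Kr\le r_k<4Kr$. Then
$B(x,r)\cap S\subseteq A_k(y)$. If $k<0$, put $k_1=k_2=0$. Otherwise, let $k_1$ be
the last level on the branch of $y$ in the second tree that is at most $k$, and let
$k_2$ be the largest multiple of $Kh$ that is at most $k_1$. In both cases
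$k_2\ge k-3Kh$, so $A_{k_2}(y)\subseteq B(x,5K2^{3Kh}r)$. By \eqref{eq:nu},
\eqref{eq:mu1} and Theorem~\ref{thm:ultra},
\begin{align*}
 \nu(B(x,r))&\le\mu_1(A_{k_1}(y))^{1-\kappa}
 \le\mu_0(A_{k_2}(y))^{(1-\kappa)(1-1/K)}\\
 &\le\mu\bigl(B(x,11K^22^{3Kh}r)\bigr)^{(1-\kappa)(1-1/K)(1-16/K)}.
\end{align*}
The last exponent is at least $1-\eps$, and the dilation depends only on $\eps$.
Letting $r\downarrow0$ gives the case $r=0$.
\end{proof}

\begin{remark}\label{rem:open}
For $1<p<2$, our results place the optimal exponent of $1/\eps$ in
$[1/p-1/2,\,3/4]$, and we do not know its value. For $L_1$ itself, with neither a
snowflake nor a bound on the range of distances, we obtain no improvement on
$O(1/\eps)$. The step that fails is Lemma~\ref{lem:average}, which needs a moment
of $\xi$ of order greater than one.
\end{remark}

We end with the two Dvoretzky-type statements contained in the skeleton theorems.
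The deduction is the one given in~\cite{MNs}.

\begin{corollary}\label{cor:size}
In Theorems~\ref{thm:main} and~\ref{thm:kashin}(i), the stated distortion bounds
hold for
\begin{enumerate}[label=(\roman*)]
\item a subset with $|S|\ge|X|^{1-\eps}$, if $X$ is finite;
\item a compact subset with $\dim_HS\ge(1-\eps)\dim_HX$, if $X$ is compact and has
finite Hausdorff dimension.
\end{enumerate}
\end{corollary}

\begin{proof}
For (i), take $\mu$ uniform. By \eqref{eq:skeleton} with $r=0$, every atom of $\nu$
has mass at most $|X|^{-(1-\eps)}$. For (ii), we may assume that $\dim_HX>0$. Put
$\beta=(1-\eps/2)\dim_HX$. Frostman's lemma for compact metric spaces~\cite{How}
gives a probability measure with $\mu(B(x,r))=O(r^\beta)$, uniformly in $x$. An
$(\eps/2)$-skeleton then carries a probability measure with
$\nu(B(x,r))=O(r^{(1-\eps/2)\beta})$. Its Hausdorff dimension is therefore at least
$(1-\eps/2)\beta\ge(1-\eps)\dim_HX$.
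\end{proof}

\begin{thebibliography}{99}

\bibitem{AT} R.~J. Adler and J.~E. Taylor, \emph{Random Fields and Geometry},
Springer, 2007.

\bibitem{As} P.~Assouad, Plongements lipschitziens dans $\R^n$,
\emph{Bull. Soc. Math. France} 111 (1983).

\bibitem{Ball} K.~Ball, Markov chains, Riesz transforms and Lipschitz maps,
\emph{Geom. Funct. Anal.} 2 (1992).

\bibitem{BBM} Y.~Bartal, B.~Bollob\'as, and M.~Mendel, Ramsey-type theorems for
metric spaces with applications to online problems,
\emph{J. Comput. System Sci.} 72 (2006).

\bibitem{BLMN} Y.~Bartal, N.~Linial, M.~Mendel, and A.~Naor, On metric Ramsey-type
phenomena, \emph{Ann. of Math.} 162 (2005).

\bibitem{BFM} J.~Bourgain, T.~Figiel, and V.~Milman, On Hilbertian subsets of finite
metric spaces, \emph{Israel J. Math.} 55 (1986).

\bibitem{CKR} G.~Calinescu, H.~Karloff, and Y.~Rabani, Approximation algorithms for
the 0-extension problem, \emph{SIAM J. Comput.} 34 (2005).

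\bibitem{CNR} A.~Chang, A.~Naor, and K.~Ren, Random zero sets with local growth
guarantees, arXiv:2410.21931.

\bibitem{FLM} T.~Figiel, J.~Lindenstrauss, and V.~Milman, The dimension of almost
spherical sections of convex bodies, \emph{Acta Math.} 139 (1977).

\bibitem{GG} A.~Garnaev and E.~Gluskin, The widths of a Euclidean ball,
\emph{Dokl. Akad. Nauk SSSR} 277 (1984).

\bibitem{How} J.~D. Howroyd, On dimension and on the existence of sets of finite
positive Hausdorff measure, \emph{Proc. London Math. Soc.} 70 (1995).

\bibitem{Kas} B.~Kashin, The widths of certain finite-dimensional sets and classes
of smooth functions, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 41 (1977).

\bibitem{Kir} M.~Kirszbraun, \"Uber die zusammenziehende und Lipschitzsche
Transformationen, \emph{Fund. Math.} 22 (1934).

\bibitem{KT} J.~Kleinberg and \'E.~Tardos, Approximation algorithms for
classification problems with pairwise relationships: metric labeling and Markov
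random fields, \emph{J. ACM} 49 (2002).

\bibitem{MP} M.~B. Marcus and G.~Pisier, Characterizations of almost surely
continuous $p$-stable random Fourier series and strongly stationary processes,
\emph{Acta Math.} 152 (1984).

\bibitem{McM} P.~McMullen, Inequalities between intrinsic volumes,
\emph{Monatsh. Math.} 111 (1991).

\bibitem{Men} M.~Mendel, Regular ultrametric skeletons, arXiv:2607.18525.

\bibitem{MN07} M.~Mendel and A.~Naor, Ramsey partitions and proximity data
structures, \emph{J. Eur. Math. Soc.} 9 (2007).

\bibitem{MNs} M.~Mendel and A.~Naor, Ultrametric skeletons,
\emph{Proc. Natl. Acad. Sci. USA} 110 (2013).

\bibitem{MNh} M.~Mendel and A.~Naor, Ultrametric subsets with large Hausdorff
dimension, \emph{Invent. Math.} 192 (2013).

\bibitem{Mil} V.~Milman, Almost Euclidean quotient spaces of subspaces of a
finite-dimensional normed space, \emph{Proc. Amer. Math. Soc.} 94 (1985).

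\bibitem{NT} A.~Naor and T.~Tao, Scale-oblivious metric fragmentation and the
nonlinear Dvoretzky theorem, \emph{Israel J. Math.} 192 (2012).

\bibitem{PT} A.~Pajor and N.~Tomczak-Jaegermann, Subspaces of small codimension of
finite-dimensional Banach spaces, \emph{Proc. Amer. Math. Soc.} 97 (1986).

\bibitem{Vit} R.~A. Vitale, The Wills functional and Gaussian processes,
\emph{Ann. Probab.} 24 (1996).

\end{thebibliography}

\end{document}
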